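# Hyperbolic polynomials are rarely dense in an isentrope: a negative answer to a question of Thurston

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston asked whether, for real polynomials of degree d ≥ 3 with real critical points, hyperbolic maps are dense in the level set of entropy h for a dense set of values h. We show that the answer is no in every degree. For 0 < h < log d, density forces e^h to be a Pisot number whose minimal polynomial is a power of x modulo 2.

## 1. Introduction

Let 𝒫_d be the space of real polynomials of degree d that map [0,1] into itself, map {0,1} into itself, and have d−1 distinct critical points in (0,1). An *isentrope* is a level set of topological entropy. A polynomial is *hyperbolic* if all its critical orbits converge to attracting cycles.

Hyperbolic maps are dense in 𝒫_d [KSS], and isentropes are connected [MTr, BvS]. Thurston asked the following (see [K, Question 1]).

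> For d ≥ 3, is there a dense set of levels h ∈ [0, log d] such that hyperbolic maps are dense in the isentrope of entropy h?

The best previous result known to us is due to Kozlovski [K]. He showed that, under a nondegeneracy condition, certain maps with all critical points but one attracted to cycles cannot be approximated by hyperbolic maps of the same entropy. This reduced the problem to the arithmetic question of whether a given isentrope contains such a map, which he left open. He conjectured that hyperbolic maps are dense in no isentrope with 0 < h < log d.

Let 𝒫_d⁺ be the open subset of 𝒫_d where p(0) = 0. Let H_d be the set of h ∈ (0, log d) such that hyperbolic maps are dense in the isentrope of entropy h of 𝒫_d⁺. Density in the corresponding isentrope of 𝒫_d implies h ∈ H_d.

Call an algebraic integer *even* if its minimal polynomial is congruent to a power of x modulo 2. Equivalently, it lies in every prime ideal above 2.

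**Theorem.** *If d ≥ 3 and log λ ∈ H_d, then λ is an even Pisot number.*

The Pisot numbers form a closed countable set [Sa]. An even Pisot number is at least 2, since its norm is a nonzero even integer.

**Corollary.** *For every d ≥ 3, the set H_d has countable closure and does not meet (0, log 2). In particular, Thurston's question has a negative answer in every degree.*

This also proves Kozlovski's conjecture at every level that is not the logarithm of an even Pisot number. We do not decide those remaining levels; see §7.

**Method.** Hu and Tresser [HT] studied the boundary of chaos by pushing the plateaus of a stunted sawtooth map. An outward push creates a homoclinic orbit, and an inward push removes orbits. A similar effect appears when we vary piecewise linear maps at constant positive entropy. Pushing one periodic turning point outward then forces another inward. The first gains homoclinic returns, while the second loses its local return. We show that this asymmetry is arithmetically incompatible with density of hyperbolicity.

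We also use Galois conjugates of piecewise linear maps, as in Thurston [T], and the lattice finiteness argument for Pisot numbers [Sc, T]. The rescaling in §6 is modelled on Tan Lei's comparison of parameter space with phase space [TL].

We use three standard facts.

**(S1)** [MT] Let R be a continuous piecewise monotone interval map of entropy log μ > 0. There are a continuous nondecreasing surjection π onto a nondegenerate interval and a map G with πR = Gπ. On the image of each lap, G is affine with slope μ or −μ, according to the orientation of the lap. A map of constant slope ±μ has entropy log μ. Also, every value in (0, log d) is the entropy of a map in 𝒫_d⁺, and the entropy of a hyperbolic map is the logarithm of an algebraic integer.

**(S2)** [dMvS, §§II.3–II.4] Let f be a piecewise linear self-map of [0,1] with d−1 turning points, f(0) = 0 and f(1) ∈ {0,1}. Suppose the preimages of the turning points are dense. Then some p ∈ 𝒫_d⁺ has the same kneading data, that is, the same signs of pⁿ(c_i) − c_j. It has the same entropy as f, and it is semiconjugate to f by a nondecreasing map taking critical points to turning points.

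This is fullness of the polynomial family. It is applied after blowing up the backward orbits of the periodic turning points into attracting basins, which gives a map with no wandering intervals or inessential attractors.

**(S3)** (Singer; see [dMvS, §II.6].) Maps in 𝒫_d and their iterates have negative Schwarzian derivative. For an interval map with this property, the immediate basin of an attracting cycle contains a critical point or an endpoint.

## 2. Frozen maps

Let b ≥ 1 and max(1, b−1) < μ < b+1. Put τ = (b+1−μ)/2 and K = ℚ(μ). For t = (t_1,…,t_b) with t_i > 0 and Σt_i = τ, put T_i = t_1+…+t_i, T_0 = 0, and

$$F_i(x)=(-1)^i\big(\mu x+2T_i-2\lceil i/2\rceil\big),\qquad c_i=\frac{i-T_{i-1}-T_i}{\mu}.$$

The points c_1 < … < c_b divide [0,1] into laps 0,…,b. Laps 0 and b are *outer*, and the others are *inner*. Let F = F_t be equal to F_i on lap i. Its turning values are v_i = 1−t_i for odd i and v_i = t_i for even i. Thus F is a sawtooth map whose tips have been cut off at depths t_i and whose plateaus have then been deleted.

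For a word W = i_1…i_n, put F_W = F_{i_n}∘…∘F_{i_1}. We say that c_j *connects to* c_k *along* W if v_j,…,F^{n−1}(v_j) lie in the open laps i_1,…,i_n and Fⁿ(v_j) = c_k. The associated *gap function* is

$$g_j(t)=(-1)^{j+1}\big(v_j-F_W^{-1}(c_k)\big).$$

It is affine in t, with coefficients in K. The connection persists at nearby t exactly when g_j(t) = 0. A positive gap means that v_j has been pushed outward.

Single out a turning point c_*. Call t *pinned* if each c_j ≠ c_* connects to a turning point other than c_*, and the b−1 gap functions have independent differentials on the hyperplane Σt_i = τ. Pinned parameters lie in K^b. Call t *frozen* if it is pinned and c_* connects to no turning point.

A *configuration*, over a field containing K, consists of points c_1,…,c_b and affine maps F_0,…,F_b of slopes (−1)^iμ with F_{i−1}(c_i) = F_i(c_i) =: v_i. Configurations form a vector space with coordinates (c_1,…,c_b,v_1). Those with F_0(0) = 0 form a subspace of dimension b, in which the F_t span an affine hyperplane missing the origin. Hence:

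(∗) *If t is pinned, every configuration satisfying its b−1 relations F_W(v_j) = c_k is, after a translation, a scalar multiple of the configuration of F_t.*

The next proposition is a version of Kozlovski's obstruction [K]. We give a proof because we need to change the degree and the period.

**Proposition 1.** *Let F_t be frozen.*

*(a) If d ≥ b+1, then log μ ∉ H_d.*

*(b) If b = 3 and t_1 = t_3, then 2^{−k} log μ ∉ H_d for all d ≥ 3 and k ≥ 1.*

*Proof.* Put P = 1 in (a) and P = 2^k in (b). Let J = [η, 1−η] and J⁻ = [μ³η, 1−μ³η]. Take η so small that the interior of J⁻ contains all turning points and turning values. Then F maps each of J and J⁻ into its own interior.

*Step 1: a topological model.* We construct f as in (S2) such that f^P = F on an affine copy of J. In (a), start with f = F.

For (b), call a piecewise linear unimodal map of [0,1] a *hump* if it vanishes at 0 and 1 and has maximum less than 1. Since μ = 4v_1−2v_2 > 2, we have F = u_2∘u_1 for the humps

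$$u_1(x)=\frac{\mu}{2v_1}\min(x,1-x),\qquad u_2(x)=2v_1\min(x,1-x).$$

Given any pair of humps, define

- ũ_1(x) = x on [−1,0] and ũ_1(x) = u_1(x) on [0,1];
- ũ_2(x) = u_2(−x) on [−1,0] and ũ_2(x) = −x on [0,1].

Extend both affinely to [−2,2], with value −2 at ±2. Then (ũ_2ũ_1)² = u_2u_1 on [0,1], and after rescaling ũ_1 and ũ_2 are humps.

Perform this operation k−1 times, and call the resulting pair u_1, u_2 again. Let f(x) = u_2(−x) on [−1,0] and f(x) = −u_1(x) on [0,1]. Extend affinely with f(±2) = ±2, and rescale to [0,1]. This bimodal map has f^P = F on a copy of [0,1].

In both cases, add any missing turning points by changing f on [r,1], with r close to 1. Choose the new turning values in (0,r), with 0 < f(x) < x on [r,1) and f(1) ∈ {0,1}.

Every orbit of f now either enters int J or lands on one of finitely many cycles without turning points. So the orbits avoiding int J have only countably many itineraries, preimages of turning points are dense, and f has entropy P⁻¹ log μ.

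*Step 2: nearby polynomials.* Take p and the semiconjugacy χ from (S2). Put Ĵ = χ⁻¹(J) and Ĵ⁻ = χ⁻¹(J⁻). For q near p, the map R = q^P|Ĵ sends each of these intervals into its own interior. It has exactly b critical points ĉ_i, corresponding to the c_i. For q = p they have the same connections as the c_i. In particular, each ĉ_j ≠ ĉ_* then lands on a superattracting cycle.

Consider the itineraries of q-orbits that avoid int Ĵ. As q → p, any limit of these is an itinerary of an f-orbit avoiding int J. The latter form a countable subshift, which has entropy zero. Numbers of words are submultiplicative, so the entropy carried by these q-orbits tends to zero. Therefore, if q is near p and has the same entropy as p, then R has entropy log μ.

*Step 3: the model of R is F.* Take such a q, and apply (S1) to R. A G-orbit converging to a cycle must land on it, because the return map multiplies small distances to a periodic point by a power of μ. So π maps each interval in an attracting basin of R into a countable set, and hence to a point.

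Let c_j ≠ c_* connect to c_k along W. For q near p, the orbit of R(ĉ_j) follows W and arrives in the same basin component as ĉ_k. So the configuration formed by the points γ_i = π(ĉ_i) and the branches of G satisfies the relations of F. By (∗), after a translation it is α times that of F.

If α ≤ 0, then all the γ_i coincide, since γ_1 ≤ … ≤ γ_b, and |G(x)−γ_1| ≥ μ|x−γ_1| for all x. This is impossible on a nondegenerate compact interval. So we may rescale to α = 1. Then G is a restriction of F, extended affinely to ℝ.

*Step 4: q is not hyperbolic.* Otherwise ĉ_* converges to an attracting cycle O ⊂ Ĵ⁻ of R, and π(O) lies on the F-orbit of v_*. Since F is frozen, π(O) contains no turning point. By (S3), the immediate basin of O contains an endpoint e of Ĵ.

By the choice of J and J⁻, the point R²(e) lies between R(e) and Ĵ⁻, in an increasing outer lap. The basin component containing R(e) meets O, so it contains R²(e). Thus π(R(e)) ∈ π(O) is fixed by an increasing outer branch, and equals 0 or 1. But the orbit of v_* stays in J⁻, a contradiction.

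So p has a neighbourhood in its isentrope containing no hyperbolic map. ∎

## 3. Three families

From now on μ > 2 is an algebraic integer. We use the following families, each with a second distinguished turning point c_∘ and a parameter region U. The number ε > 0 is sufficiently small.

| Family | Range | c_* | c_∘ | Coordinates on U |
|---|---|---|---|---|
| (A) | b = 2, 2 < μ < 3 | c_1 | c_2 | t_2 ∈ (0,τ) |
| (B) | b ≥ 3, b ≤ μ < b+1 | c_1 | c_2 | t_2,…,t_b ∈ (0,ε) |
| (C) | b = 3, t_1 = t_3, 2 < μ < 4, μ a unit | c_2 | c_1 | t_1 ∈ (0,ε) |

Sections 3–6 prove the following.

**Proposition 2.** *Unless μ is an even Pisot number, each of these families contains a frozen parameter.*

In (B) and (C), each v_j ≠ v_* stays in the open outer laps for a time N_0(ε), which tends to infinity as ε → 0. Call a gap function g_j *relevant* if its word is an initial piece of the itinerary of v_j at some parameter of U. For c_j ≠ c_* in (B) and (C), require also that the word has length at least N_0. The gap function of every connection in U is relevant.

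**Lemma 3.** *The following hold uniformly over relevant gap functions.*

1. *In (B), ∂g_j/∂t_k = −δ_{jk} + o(1) as ε → 0, for j,k ≥ 2.*
2. *In (B) with μ > 3, all ∂g_*/∂t_k lie between two positive constants.*
3. *In (A) and (C), the derivatives of g_* and −g_∘ lie between two positive constants.*

*Proof.* Let a dot denote the derivative in one coordinate, and put y = F_W⁻¹(c_k). We have |Ṫ_i| ≤ 1 and Ṫ_0 = Ṫ_b = 0. Applying F_i⁻¹ changes a velocity a to (±a−2Ṫ_i)/μ. Hence |ẏ| ≤ 2/(μ−1). If W begins with N_0 outer letters, then |ẏ| = O(μ^{−N_0}).

This proves (1), (2) and case (C), since v_* moves outward at speed 1 in (B) and at speed 2 in (C).

In (A) we have ċ_1 = ċ_2 = 1/μ. The velocity rule is

$$a\mapsto a/\mu\ \text{ for an outer lap},\qquad a\mapsto(2-a)/\mu\ \text{ for lap }1.\tag{1}$$

So 0 ≤ ẏ ≤ 2/μ < 1, while ġ_1 = 1−ẏ and ġ_2 = ẏ−1. ∎

The independence in the definition of "pinned" is therefore automatic in U. In (C) this follows from the same estimate, with t_1 and t_3 as separate coordinates.

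Suppose c_* also has a connection at a pinned parameter, and assume μ > 3 in (B). Then Lemma 3 gives

$$g_*=-\sum_j\rho_j g_j,\qquad \rho_j\in K,\ \rho_j>0.\tag{2}$$

The sum is over j ≥ 2 in (B), and has the single term g_∘ in (A) and (C). So an outward push is balanced by an inward push of c_*.

**Lemma 4.** *(a) Pinned parameters at which every c_j ≠ c_* connects to c_∘ are dense in U.*

*(b) Fix t ∈ U. There is an interval V containing [c_1,c_2] in its interior with the following property. Every interval contains, for two consecutive values of n, a subinterval that Fⁿ maps onto V without meeting a turning point earlier.*

*Proof.* Consider a segment of pairs (t,x) of one of two kinds. Either t is fixed, or x = v_j(t) and t moves in a direction in which the relevant g_j have derivatives bounded away from zero.

Choose nested subsegments such that, on the nth, the points x,…,F^{n−1}(x) stay in open laps. There Fⁿ(x)−c_k is affine, with slope of modulus at least a constant times μⁿ for large n. So the nth subsegment has length O(μ⁻ⁿ). If Fⁿ(x) meets at most one turning point, we can keep at least half of the subsegment at the next step. Since μ > 2, this cannot go on forever.

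Hence some Fⁿ(x) runs across an inner lap, and F^{n+1}(x) runs from one turning value to the next.

In (A) and (B), every interval between consecutive turning values contains [c_1,c_2] in its interior. For [v_2,v_1], use c_2 < 2v_1/μ < v_1 and v_2 < c_1. The last inequality holds by symmetry in (A) and because ε is small in (B). The other intervals contain [ε,1−ε].

In (C), an arc from v_2 < τ to 1−t_1 contains an arc from 1−(3/4)μ^{−m} to 1−t_1, provided m is fixed and large and ε is small. This arc lies in lap 3, and its next m−1 images lie in lap 0. Its mth image runs from 3/4 to μ^m t_1, so it crosses [c_1,c_2]. The same holds with m+1 in place of m.

This proves (b); in (A) and (B), consecutive values of n occur because lap 1 covers itself. It also proves (a) in (A) and (C).

In (B), create the connections for j = 2,…,b in turn. At stage j, vary t_j, keep the t_k with k > j fixed, and preserve the earlier connections. Lemma 3(1) gives the required derivative bound. ∎

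**The local model.** Suppose a turning point c connects to itself at t⁰, with period m and gap function g. Put M = μ^m and β = μ^{m−1}g. In a coordinate X = ±(x−c(t)), for (t,x) near (t⁰,c), the map F^m is

$$X\mapsto M|X|-\beta(t).\tag{3}$$

If β > 0, there is a small horseshoe, and c has preimages near itself. If β < 0, then c has no preimage under this local return map.

## 4. A parity obstruction, Salem numbers and non-units

For large N, define the following words, where exponents denote repetition.

| Case | W_j |
|---|---|
| (A) or (B), j = 2 | 0^N 1^N |
| (B), j ≥ 4 even | 0^N 2^{2N} (j−1)^N |
| (B), j ≥ 3 odd, b even | b^N (j−1)^N |
| (B), j ≥ 3 odd, b odd | b 0^N 2^{2N} b^{N−1} (j−1)^N |
| (C), j = 1 | 3 0^{2N} 3^{N−2} 0^N 3 |

**Lemma 5.** *For large N there is a pinned parameter t^N ∈ U at which each listed c_j connects to itself along W_j. Its coordinates on U tend to zero.*

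*Proof.* The inverse branches used map (0,1) into itself. So F_{W_j}⁻¹(c_j) lies in (0,1), within μ^{−N} of 0 for even j and within μ^{−N} of 1 for odd j. Brouwer's theorem, on a small closed cube of coordinates, gives a solution of the equations v_j = F_{W_j}⁻¹(c_j) with 0 < t_j < μ^{−N}.

It remains to check that each point pulled back by F_i lies in the interior of the image of lap i.

For W_2 this holds because c_2 < v_1 and v_2 < c_1. It follows that t_2 ≥ c_1μ^{−N}.

For the other words in (B), the laps i ≥ 2 cover [μ^{−N},1−μ^{−N}], and the image of lap b extends to the endpoint F(1). So only the first pullback by F_0 needs checking. It is applied to a point within μ^{−2N} of the fixed point of F_2. That fixed point is 2(1−T_2)/(μ−1) ≤ v_1−t_2. Since t_2 > μ^{−2N}, the point lies below v_1, as required.

In (C), laps 0 and 3 have image [0,1−t_1], and t_1 < μ^{−2N}. Every point pulled back is at distance at least a constant times μ^{−N} from 1. Finally, c_3 connects to c_1 because v_3 = v_1. ∎

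We now view t^N in other completions of K. **From here on, N tends to infinity through factorials.**

Let w be a place of K. Translate and rescale the configurations of t^N so that c_∘ = 0 and they lie in a compact set of nonzero configurations over K_w. Consider any limit configuration.

- If |μ|_w < 1, then F_i^N tends to the constant map whose value is the fixed point of F_i.
- If w is finite and |μ|_w = 1, then (±μ)^N → 1. So F_i^N tends to the identity, and so does each F_{W_j}.

In (A) and (B), both cases give v_j = c_j for j ≥ 2 in the limit. For 2 ≤ j < b, the points c_j and c_{j+1} are then both fixed by F_j, so they coincide. After rescaling, the limit is

$$c_1=-1,\quad c_2=\dots=c_b=0,\quad F_0(x)=\mu(x+2),\quad F_i(x)=(-1)^i\mu x\ \ (i\ge1).\tag{4}$$

In (C), the second case gives c_1 = v_1 = 0, c_2 = −1 and c_3 = −2. The first case gives

$$c_1=F_3(\text{fixed point of }F_0).\tag{5}$$

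Suppose μ is not even, and fix a prime 𝔮 above 2 with μ ∉ 𝔮. Call t ∈ K^b *separated* if, in the affine coordinate with c_∘ = 0 and c_* = −1, the numbers v_∘ and c_j ≠ c_* all have positive 𝔮-adic valuation. This condition is 𝔮-adically open. By the limits above, t^N is separated for large N.

**Lemma 6.** *At a separated parameter, the orbit of c_* contains no other turning point.*

*Proof.* We have F_i(x) = F_{i−1}(2c_i−x). Starting from a branch adjacent to c_∘, we see that all branches have 𝔮-integral coefficients and reduce to x ↦ μx modulo 𝔮. So the orbit of c_* consists of 𝔮-adic units. ∎

**Lemma 7.** *Suppose μ is a Salem number, or a non-unit that is not even. Then t^N is frozen for large N.*

*Proof.* Salem numbers are units, so they are not even. By Lemma 6 it suffices to show that c_* is not periodic.

Let w be a place with |μ|_w < 1. A periodic point is fixed by a composition of branches. So it lies in every nonempty closed subset of K_w that all branches preserve. We find such a set missing c_*.

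If μ is a non-unit, we are in (A) or (B). Take a finite place with |μ|_w < 1. For configurations near (4), all branches preserve the maximal ideal, which does not contain c_*.

If μ is Salem, take the real place at which μ becomes z = 1/μ ∈ (0,1/2). In (A) and (B), the limit branches are ±zx and z(x+2). For 2z < a < 1, they map [−a,2] into its interior. This interval misses c_* = −1, and both properties persist for large N.

In (C), translate the limit so that c_2 = 0, c_1 = −s, c_3 = s, and write v = v_1 = v_3. The branches are v ± z(x±s). Relation (5) becomes

$$(1-2z)v=-(1-2z^2)s.$$

Rescale so that v = 1−2z² and |s| = 1−2z. For x ∈ [0,2v],

$$|F_i(x)-v|\le z(2v+|s|)=v-(1+z)(1-2z)^2<v.$$

So all branches map [0,2v] into its interior. They therefore map a slightly smaller closed interval into its own interior, and this persists for large N. That interval misses c_* = 0. ∎

## 5. Pisot units

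**Lemma 8.** *If μ is a Pisot unit, then U contains a frozen parameter.*

*Proof.* Note that μ > 3 in (B). Fix a separated parameter t⁰ = t^N. If it is not frozen, then by Lemma 6 the point c_* connects to itself, with some period m_*.

In (B), restrict to the line on which the connections of c_3,…,c_b persist. In (A) and (C), use the whole family. By (2) and (3), this line has a coordinate δ, defined over K and vanishing at t⁰, in which the return maps are

$$X\mapsto M|X|-\delta\ \text{ near }c_\circ,\qquad Y\mapsto L|Y|+\kappa\delta\ \text{ near }c_*,\qquad\kappa>0.\tag{6}$$

*Closing up a homoclinic orbit of c_∘.* Take η > 0 small. By Lemma 4(b), an inverse branch of an iterate maps [−η,η] into (0,η) in the coordinate X, passing only through open laps. For small δ it continues as

$$E_\delta(X)=\theta X+a+e\delta,\qquad \theta=\pm\mu^{-k},\quad a,e\in K.$$

Fix ν ≥ 1, to be chosen below, and put σ = (θ^ν−1)/(θ−1). Then σa = E_0^ν(0) ∈ (0,η).

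For δ > 0, the orbit of X = 0 reaches δ(1+(M−2)Mⁿ)/(M−1) after n+1 returns, as long as this is less than η. The point δ(1−M⁻ⁿ)/(M−1) reaches 0 after n returns. The map E_δ^ν takes the second point to the first when δ equals

$$\delta_n=\frac{(M-1)\sigma a}{1+(M-2)M^n-\theta^\nu(1-M^{-n})-(M-1)\sigma e}.$$

This sequence has three properties.

- In ℝ, δ_n → 0 from above. So for large n, the point c_∘ connects to itself at δ_n, and δ_n is pinned.
- At every other archimedean place, |M| < 1. The term M⁻ⁿ dominates the denominator, so δ_n → 0 there too.
- At 𝔮, as n runs through factorials, δ_n → σa/(1−σe). Choosing ν to be a large factorial makes σ as small as we wish at 𝔮. So we can ensure that δ_n is separated for large factorials n.

It remains to show that c_* is not periodic at δ_n for large n.

*The point c_* cannot close up.* Suppose it is periodic for infinitely many n. Follow its cycle backward, as c_* = x_0^{(n)}, x_1^{(n)}, x_2^{(n)}, …. Pass to a subsequence along which the lap containing x_k^{(n)} is eventually constant for each k.

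Then x_k^{(n)} is eventually a fixed affine function of δ_n with coefficients in K. So it converges, at every archimedean place, to one element x_k ∈ K. These limits form a backward orbit of c_* under F_{t⁰}.

Since μ is a unit, the x_k lie in one fractional ideal. They are bounded in ℝ. At the other archimedean places, the branches at δ_n are uniform contractions with bounded coefficients. So periodic points are uniformly bounded there, and hence so are the x_k.

It follows that {x_k} is finite. A backward orbit in a finite set consists of periodic points, so this one is the cycle of c_*. In particular, x_{m_*} = c_*.

Thus, for large n in the subsequence, c_* has a preimage under the local return map (6). This says that L|Y|+κδ_n = 0 for some Y, which is impossible. ∎

## 6. An expanding conjugate

**Lemma 9.** *If μ has a conjugate z ≠ μ with |z| > 1, then U contains a frozen parameter.*

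Suppose not. Then at every pinned parameter in U, all turning points have finite orbits. Write x ↦ x′ for the embedding K → ℂ with μ′ = z. Again μ > 3 in (B).

We will choose a pinned parameter t⁰, either from Lemma 4(a) or from Lemma 5. At such a parameter, each periodic turning point connects to itself.

### 6.1. Galois conjugation extends continuously

For a sequence of letters ω = i_1i_2… and a complex parameter u, put

$$\Phi(\omega,u)=\lim_{n\to\infty}F_{i_1}^{-1}\circ\dots\circ F_{i_n}^{-1}(0),$$

where the branches are formed with (z,u) in place of (μ,t). Since |z| > 1, the function Φ is jointly continuous, and |Φ(ω,u)| ≤ C(1+|u|).

Suppose t ∈ K^b and x has a finite F_t-orbit. Then x ∈ K, and the conjugates of its iterates are bounded. Hence

$$x'=\Phi(\omega,t')\quad\text{for every itinerary }\omega\text{ of }x.\tag{7}$$

At t⁰, a point with more than one itinerary has a finite orbit. So φ(x) = Φ(ω(x),(t⁰)′) is well defined on [0,1]. It is continuous, because limits of itineraries are itineraries. On each lap, it intertwines the branch of F with the conjugate branch.

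Points with finite orbit are dense by Lemma 4(b), and φ is injective on them. So φ is constant on no interval.

Let c be a periodic turning point, and write the coordinate of (3) as x = c+sX with s = ±1. For small X ≥ 0, put ψ_c(X) = s(φ(c+sX)−c′). Then

$$\psi_c(0)=0,\qquad\psi_c(MX)=M'\psi_c(X).$$

Write ψ = ψ_{c_∘}. Let Σ be the group of positive r ∈ K such that ψ(rX) = r′ψ(X) for all small X. It contains the number M attached to c_∘.

**Claim 1.** *The function ψ is not linear near 0. There is ε_0 > 0, depending only on μ, such that Σ contains no r with 0 < |r−1| < ε_0.*

*Proof.* Suppose φ is affine on an interval, with slope C ≠ 0. By Lemma 4(b), its slope on V is C(z/μ)ⁿ for two consecutive values of n. So z = μ, a contradiction.

Consider the positive elements of K having a nonzero power in μ^ℤ. They form a torsion-free rank-one subgroup of a finitely generated group of S-units. This subgroup is cyclic, so it is discrete in ℝ_{>0}. Choose ε_0 so that it contains no r with 0 < |r−1| < ε_0.

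If such an r lay in Σ, then r and M would generate a dense subgroup of ℝ_{>0}. Extend ψ to (0,∞) by ψ(MX) = M′ψ(X). By continuity, ψ is then a nonzero multiple of a continuous character of ℝ_{>0}. So ψ(X) = CX^α, with Re α > 0.

By Lemma 4(b), some small X_0 > 0 has a neighbourhood that an iterate maps affinely onto a neighbourhood of c_∘, sending X_0 to c_∘. On one side of X_0, therefore,

$$\psi(X_0\pm Y)-\psi(X_0)=C_1Y^\alpha,\qquad C_1\ne0.$$

But CX^α has a finite nonzero derivative at X_0. So α = 1, which we have excluded. ∎

### 6.2. Comparing escape rates

Put ξ = t−t⁰. Suppose the orbit of a turning point arrives near a periodic turning point c with |X| = X_0, where ℓ := X_0−β/(M−1) > 0. By (3), after n ≥ 1 further returns its coordinate is

$$\frac{\beta}{M-1}+M^n\ell,\tag{8}$$

as long as this remains small. We call ℓ its *escape rate*. For c itself we may take

$$\ell=\frac{|\beta|}{M-1}\ \text{ if }\beta<0,\qquad \ell=\frac{(M-2)\beta}{M-1}\ \text{ if }\beta>0.\tag{9}$$

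In the second case we start after one return.

**Claim 2.** *Suppose that, on an open cone of perturbations ξ, some turning points c_j have escape rates ℓ_j(ξ) > 0 near periodic turning points c(j). Suppose the ℓ_j are linear forms over K that span the dual of the parameter space. If Σ_j a_jℓ_j = 0 with a_j ∈ K, then*

$$\sum_j a_j'\,\psi_{c(j)}(\ell_j(\xi))=0$$

*for all small ξ in the cone.*

*Proof.* Let Q = μ^m, where m is a common multiple of the periods. By Lemma 4(a), choose pinned parameters t⁰+ξ_n with Qⁿξ_n → ξ. By (8), at t⁰+ξ_n the orbit of c_j contains a point with coordinate

$$X_{j,n}=p_j(\xi_n)+Q^n\ell_j(\xi_n)\longrightarrow\ell_j(\xi),$$

where p_j is a fixed linear form over K.

This point has a finite orbit, so (7) gives |X′_{j,n}| ≤ C(1+|ξ′_n|). The conjugate forms ℓ′_j also span. Hence

$$|Q'|^n\,|\xi_n'|\le C_2(1+|\xi_n'|).$$

Since |Q′| > 1, we get ξ′_n → 0.

By (7) and the continuity of Φ, it follows that X′_{j,n} → ψ_{c(j)}(ℓ_j(ξ)). Now conjugate the identity Σ_j a_jX_{j,n} = Σ_j a_jp_j(ξ_n) and let n → ∞. ∎

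### 6.3. Family (B)

Take t⁰ = t^N, and the cone on which g_j < 0 for all j ≥ 2. The rates ℓ_2,…,ℓ_b given by (9) are coordinates on this cone. By (2), g_1 is a combination of them with all coefficients positive.

If c_1 connects to itself, its escape rate is a positive multiple of g_1. If it connects to some c_k with k ≥ 2, its escape rate is a positive multiple of g_1 plus ℓ_k. In both cases ℓ_1 = Σ_{j≥2} a_jℓ_j with all a_j > 0. Claim 2 gives

$$\psi_{c(1)}\Big(\sum_{j\ge2}a_jX_j\Big)=\sum_{j\ge2}a_j'\,\psi_{c_j}(X_j)$$

for all small X_j > 0, and by continuity for all small X_j ≥ 0.

There are at least two variables. Setting all but one equal to zero identifies each term on the right as ψ_{c(1)}(a_jX_j). So ψ_{c(1)} is additive, and hence linear. Then ψ = ψ_{c_2} is linear too, contradicting Claim 1.

### 6.4. Families (A) and (C)

By Lemma 3, only finitely many parameters have a connection of any given length. So we can choose t⁰ with the connections of both c_∘ and c_* as long as we wish.

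In (C) we take t⁰ = t^N, so c_* connects to itself by Lemma 6. In (A) we take t⁰ from Lemma 4(a), inside an interval U_0 specified below. Use δ = β_∘ as the parameter.

**Case 1: c_* connects to itself.** The return maps are those of (6). By (9), the ratio ℓ_*/ℓ_∘ is

$$\kappa_+=\frac{\kappa(M-1)}{(L-1)(M-2)}\ \text{ for }\delta>0,\qquad\kappa_-=\frac{\kappa(M-1)(L-2)}{L-1}\ \text{ for }\delta<0.$$

Claim 2 gives ψ_{c_*}(κ_±X) = κ′_±ψ(X). So Σ contains L and κ_−/κ_+, as well as M. It therefore contains (1−2/L)(1−2/M). For large L and M, this contradicts Claim 1.

**Case 2: in (A), c_1 connects to c_2.** Suppose this takes k iterates, and that c_2 has period m. The orbit of c_1 arrives at |X| = κ|δ|, where now κ = μ^{k−m}|ġ_1/ġ_2|. Put D = κ(M−1). It is comparable to μ^k, so it is large.

The ratio ℓ_*/ℓ_∘ is D+1 for δ < 0, and (D−1)/(M−2) for δ > 0. By Claim 2, both numbers lie in Σ. Hence so does

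$$\frac{D-1}{D+1}\cdot\frac{M}{M-2}.$$

For large D and M, Claim 1 forces this to equal 1. Thus D = M−1, that is, κ = 1.

In the notation of Lemma 3, |ġ_j| = 1−ẏ_j. Both words begin with an outer letter, so (1) gives 0 ≤ ẏ_j ≤ 2/μ² < 1/2. Since μ > 2, the equality κ = 1 forces k = m and ẏ_1 = ẏ_2. We now choose U_0 so that this cannot happen.

We have μτ < 1. Let n ≥ 1 be maximal with μⁿτ ≤ 1. Equality would give

$$\mu^n=2(\mu^{n-1}+\dots+\mu+1).\tag{10}$$

By Brauer's theorem [B], the positive root of xⁿ−a_1x^{n−1}−…−a_n, with integers a_1 ≥ … ≥ a_n ≥ 1 and n ≥ 2, is a Pisot number. As μ is not Pisot, we have μⁿτ < 1.

It follows that, throughout U, the itineraries of v_2 and v_1 begin with 0ⁿ and 2ⁿ respectively. Thus

$$x:=F^n(v_2)=\mu^nt_2,\qquad F^n(v_1)=x+\Delta,\qquad\Delta=1-\mu^n\tau>0.$$

Both Δ and c_2−c_1 are independent of the parameter. By maximality of n, the point x crosses c_1 at an interior parameter.

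If Δ < c_2−c_1, take U_0 just before this crossing. Otherwise take U_0 just after it. On U_0, one of x and x+Δ lies in the open lap 1, and the other lies in an open outer lap.

By (1), one of ẏ_1, ẏ_2 is then at least μ^{−n−1}(2−2/μ), and the other is at most μ^{−n−1}(2/μ). They differ because μ > 2. This contradiction proves Lemma 9. ∎

**Proof of Proposition 2.** An algebraic integer μ > 1 is Pisot, is Salem, or has another conjugate outside the closed unit disc. Lemmas 7, 8 and 9 cover all these cases except even Pisot numbers. ∎

## 7. Proof of the Theorem

Let log λ ∈ H_d. By (S1), λ is an algebraic integer.

Suppose λ < 2. By Proposition 1(a) with b = 1, the tent map of slope λ is not frozen, so its turning point is periodic. Writing this map as x ↦ 1−λ|x|, we see that λ is a root of a polynomial with all coefficients ±1. So λ is a unit.

Choose k ≥ 1 with μ = λ^{2^k} ∈ [2,4). Then μ is a unit, so μ > 2 and μ is not even. By Proposition 2, family (C) contains a frozen parameter. This contradicts Proposition 1(b).

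Hence λ ≥ 2. If λ is not an even Pisot number, then λ > 2. Take μ = λ and b = ⌊λ⌋ ≤ d−1. By Proposition 2, family (A) or (B) contains a frozen parameter. This contradicts Proposition 1(a). ∎

**The remaining levels.** The exception in Proposition 2 cannot simply be removed. For the even Pisot numbers defined by (10) with n ≥ 2, such as 1+√3, the computation in §6.4 gives F^{n+1}(c_1) = F^{n+1}(c_2) throughout family (A). That family then has no frozen parameter. These levels are natural candidates for counterexamples to Kozlovski's conjecture in 𝒫_3⁺, and we leave them open.
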